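\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Factorization of Quasiconformal Maps and Quasispheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $n\geq 3$, $n\neq 4$, every $K$-quasiconformal homeomorphism of $\RR^n$ is a composition of boundedly many maps with maximal dilatation at most $1+\epsilon$. This answers Gehring's factorization question in these dimensions. In particular, every quasisphere is reached from the round sphere by a bounded number of nearly conformal deformations. In dimension four we obtain the same conclusion when $K$ is close to 1. We also show that a conformal structure with small mean oscillation is induced, up to a small uniform error, by a diffeomorphism of $\RR^n$.
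\end{abstract}

\maketitle

\section{Introduction}

A \emph{quasisphere} in $\RR^n$ is a set of the form $f(S^{n-1})$, where $f$ is a quasiconformal homeomorphism of $\RR^n$. The geometry of these sets is best understood when $f$ is nearly conformal. Mattila and Vuorinen \cite{MV} showed that such a quasisphere is close to a hyperplane at every location and scale, and Prause \cite{P} derived this from the quasisymmetry of $f$. Badger, Gill, Rohde and Toro \cite{BGRT} and Azzam, Badger and Toro \cite{ABT} turned these estimates into criteria for rectifiability. In the plane, nearly conformal maps generate the whole theory, because every quasiconformal map is a finite composition of them. The aim of this article is to prove the same in space.

We first fix terminology. A homeomorphism $f\in W^{1,n}_{\mathrm{loc}}$ of $\RR^n$ is \emph{$K$-quasiconformal} if its \emph{maximal dilatation}
\begin{equation}
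K_f=\esssup\,\max\left\{\frac{\|Df\|^n}{|\det Df|},\ \|(Df)^{-1}\|^n|\det Df|\right\}
\end{equation}
is at most $K$. We use the standard compactness, quasisymmetry and convergence theorems for these maps \cite{V,Re} without further comment. We also use Gehring's theorem \cite{G1} that $|\det Df|$ is an $A_\infty$ weight.

When $n=2$, a factorization into maps of small dilatation comes from multiplying the Beltrami coefficient by a parameter and applying the measurable Riemann mapping theorem. No such theorem holds when $n\geq3$. The question whether factorization survives in space was raised by Gehring; see \cite{G2}. Freedman and He \cite{FH} showed that the related bi-Lipschitz problem can require unexpectedly many factors. Fletcher and Markovic \cite{FM} factored $C^1$ diffeomorphisms of spheres, with a number of factors that depends on the map. David, Romney and Schul \cite{DRS} factored bi-Lipschitz maps off a set of small measure. In the negative direction, McMillan \cite{Mc} recently found indecomposable quasiconformal maps of certain manifolds. Our main result is that Euclidean space has no such maps, even in the dimensions where exotic spheres exist.

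\begin{theorem}\label{ThmMain}
Let $n\geq3$, $n\neq4$. For every $K\geq1$ and $\epsilon>0$ there is an integer $P=P(n,K,\epsilon)$ such that every $K$-quasiconformal map $f:\RR^n\to\RR^n$ can be written as
\begin{equation}
f=f_P\circ\dots\circ f_1,
\end{equation}
where each $f_i:\RR^n\to\RR^n$ is $(1+\epsilon)$-quasiconformal.
\end{theorem}

\begin{corollary}
Let $n\geq 3$, $n\neq4$, and let $\Sigma$ be the image of $S^{n-1}$ under a $K$-quasiconformal map of $\RR^n$. Then there are quasispheres $S^{n-1}=\Sigma_0,\Sigma_1,\dots,\Sigma_P=\Sigma$, $P=P(n,K,\epsilon)$, each the image of the preceding one under a $(1+\epsilon)$-quasiconformal map of $\RR^n$.
\end{corollary}

Thus no invariant of quasispheres that is stable under nearly conformal maps can distinguish one of them from the round sphere. By the bound for the weak quasisymmetry constant in \cite[Theorem 2.7]{P}, the factors may also be taken weakly $(1+\epsilon)$-quasisymmetric. The proof uses compactness and gives no explicit value of $P$.

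Dimension four is excluded only because we use smoothing theory. We do not know whether Theorem \ref{ThmMain} holds there, but its local form does.

\begin{theorem}\label{ThmLocal}
For every $n\geq3$, including $n=4$, there is $K_0>1$ such that the conclusion of Theorem \ref{ThmMain} holds for all $K\leq K_0$ and all $\epsilon>0$.
\end{theorem}

Both theorems rest on a substitute for the measurable Riemann mapping theorem. Let $\cX$ be the space of \emph{conformal structures}, that is, positive definite matrices with determinant 1. An invertible matrix $M$ acts on $\cX$ by $M^*g=|\det M|^{-2/n}M^TgM$, and we write $[M]=M^*I$. This action preserves the metric
\begin{equation}
d(g,g')=\tfrac12\log\frac{\lambda_{\max}(g^{-1}g')}{\lambda_{\min}(g^{-1}g')}.
\end{equation}
If $F$ and $F'$ are quasiconformal, then
\begin{equation}\label{dK}
\log K_{F'\circ F^{-1}}\leq (n-1)\esssup d([DF],[DF']).
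\end{equation}

\begin{theorem}\label{ThmSlow}
Given $n\geq3$, $L>0$ and $\epsilon>0$, there is $\delta>0$ with the following property. Let $g:\RR^n\to\cX$ be continuous and equal to $I$ outside a bounded set. Suppose that $d(g,I)\leq L$ and that
\begin{equation}\label{bmo}
\frac1{|Q|}\int_Q|g-g_Q|\leq\delta\quad\text{for every cube }Q,
\end{equation}
where $g_Q$ is the mean of $g$ on $Q$. Then there is a sense-preserving diffeomorphism $h$ of $\RR^n$ with $d([Dh],g)\leq\epsilon$ everywhere.
\end{theorem}

The deduction of Theorem \ref{ThmMain} goes as follows. We realize $f$ as the end of a smooth flow that builds in one scale after another. Because the Carleson packing condition limits how often the derivative can change, the flow splits into generations whose supports become sparse. We group the generations into periods of length $P$ and run only the first $s$ generations of each period. Skipping the others creates a bounded error in the conformal structure. Theorem \ref{ThmSlow} removes this error slowly during the next period. The resulting maps, for $s=0,\dots,P$, form a chain from the identity to $f$.

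Several ideas are borrowed. The scale-by-scale correction in Theorem \ref{ThmSlow} is a nonlinear relative of Uchiyama's decomposition of BMO \cite{U}. It uses corrugations, as in the snowballs of David and Toro \cite{DT}, and it exploits the failure of rank-one convexity that Iwaniec \cite{I} discovered for the linear dilatation. The construction of the flow follows the method of Carleson \cite{Ca} and Tukia and V\"ais\"al\"a \cite{TV2}, in which uniform bounds come from finitely many local choices.

There are three further sections. Theorem \ref{ThmSlow} is proved in \S2. In \S3 we factor the end map of a flow. In \S4 we construct the flow and deduce Theorems \ref{ThmMain} and \ref{ThmLocal}. From now on all maps are sense-preserving. We fix a smooth radial probability density $\rho$ supported in $B(0,1)$ and write $\rho_r(x)=r^{-n}\rho(x/r)$.

\section{Mean Oscillation and Approximate Flatness}

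In this section we prove Theorem \ref{ThmSlow} and then localize it. We measure the failure of conformality by
\begin{equation}
\Phi(A)=\min_{t>0}W(tA),\qquad W(A)=\tr\big((A^TA-I)^4\big).
\end{equation}
Where the gradient of $\Phi$ is an invertible matrix, we can prescribe the first order change of $\Phi(Dh)$ by solving a divergence equation. The next lemma says that everywhere else a corrugation lowers $\Phi$ at second order.

\begin{lemma}\label{dichotomy}
The function $\Phi$ is smooth on the set of invertible matrices that are not conformal. If $A$ is such a matrix and $N=D\Phi(A)$ is singular, then there are $a,b\in\RR^n$ such that
\[
a^TNb=0,\qquad Nb\neq0,\qquad D^2\Phi(A)[a\otimes b,a\otimes b]<0.
\]
\end{lemma}

\begin{proof}
The function $W(tA)$ is a convex polynomial in $t^2$, with positive second derivative unless $A$ is conformal. This gives smoothness. Scale $A$ so that the minimum occurs at $t=1$, and put $E=A^TA-I$. Since $W\geq\Phi$ with equality at $A$, we have $N=DW(A)=8AE^3$ and $D^2\Phi(A)\leq D^2W(A)$. Minimality gives $\tr(E^3(I+E))=0$, so $E$ has eigenvalues of both signs. As $N$ is singular, $Ee=0$ for some unit vector $e$.

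Choose $b'\perp e$ close to a vector $b_0\perp e$ with $b_0^TE^3b_0=0$ and $E^3b_0\neq0$, in such a way that $q=b'^TE^3b'<0$. Put $w=qE^3b'/|E^3b'|^2$. Then $|Ew|^2=O(q^2)$, so we may assume $q+|Ew|^2<0$. For small $\tau>0$ let
\[
b=e+\tau b',\qquad c=e+\tau(w-b'),\qquad a=A^{-T}c.
\]
Then $Nb\neq0$ and $a^TNb=8\tau^2(w-b')^TE^3b'=0$. Moreover
\[
W(A+t\,a\otimes b)=\tr\big((E+tE_1+t^2E_2)^4\big),
\]
where $E_2=|a|^2b\otimes b$, $|a|^2=1+O(\tau^2)$, and $E_1=c\otimes b+b\otimes c$. Since $EE_1=\tau Ew\otimes e+O(\tau^2)$, the coefficient of $t^2$ is
\[
4\tr(E^3E_2)+4\tr(E^2E_1^2)+2\tr(EE_1EE_1)=4\tau^2(q+|Ew|^2)+O(\tau^3)<0.\qedhere
\]
\end{proof}

Next we resolve $g$ into scales and build a potential $u_k$ that pays for all later changes of $g$. The stopping time below is the usual one for BMO; see \cite{Ga}. Let $\cK$ be the convex hull of $\{g\in\cX:d(g,I)\leq L\}$. In the rest of the proof of Theorem \ref{ThmSlow}, constants $c$ and $C$ depend only on $n$, $L$ and $\epsilon$. Constants $C_\Lambda$ may also depend on $\Lambda$.

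\begin{lemma}\label{potential}
Let $\Lambda\geq4$ be an integer, $r_k=\Lambda^{-k}$ and $H\geq1$. Let $g$ be as in Theorem \ref{ThmSlow}, with $\delta$ small in terms of $\Lambda$ and $H$. After a dilation of the domain, there are smooth maps $g_k:\RR^n\to\cK$, $0\leq k\leq k_*$, with $g_0=I$ and $|g_{k_*}-g|\leq3\delta$. There are also smooth functions $p_k$, and functions $0\leq u_k,\nu_k,\mu_k\leq C_\Lambda H\delta$, such that on $B(x,r_k)$
\begin{gather}
|g_{k+1}-g_k|+\sum_{i=1}^3r_{k+1}^i|\nabla^ig_k|\leq C_\Lambda\mu_k(x),\label{pot1}\\
\sum_{i=1}^3r_{k+1}^{i-2}|\nabla^ip_k|\leq C_\Lambda\nu_k(x),\label{pot2}
\end{gather}
and everywhere
\begin{equation}\label{pot3}
u_{k+1}-u_k\leq\Delta p_k-cH(\nu_k^2+\mu_k).
\end{equation}
\end{lemma}

\begin{proof}
Call the cubes of the grid of side $r_k$ the cubes of level $k$. Dilate so that $\int_Q|g-I|\leq\delta$ for all cubes of level 0. Select these cubes and give them the value $I$. Inductively, select a cube $Q$ if $g_Q$ differs by more than $2\delta$ from the value of the smallest selected cube that strictly contains $Q$, and give it the value $g_Q$. By Chebyshev's inequality, the maximal selected cubes strictly inside a selected cube cover at most half of it.

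Let $g^{(k)}$ equal, on each cube of level $k$, the value of the smallest selected cube containing that cube. Put $g_k=g^{(k)}*\rho_{r_k}$. Since $g$ is uniformly continuous, $|g_{k_*}-g|\leq 3\delta$ for large $k_*$. By \eqref{bmo}, the left side of \eqref{pot1} is at most $C_\Lambda\delta$. It vanishes on $B(x,r_k)$ unless $x$ belongs to the set $E_k$ of points within $2r_k$ of the boundary of a selected cube of level at most $k+1$. So \eqref{pot1} holds with $\mu_k=\delta1_{E_k}$. Let $E_k^+$ be the $r_k$-neighborhood of $E_k$. For every ball $B$ of radius $r_k$,
\begin{equation}\label{pack}
\sum_{j\geq k}|E_j^+\cap B|\leq C_\Lambda r_k^n.
\end{equation}
Indeed, near $B$ the boundaries of selected cubes of level at most $k$ lie in boundedly many hyperplanes, and each smaller selected cube $Q$ contributes at most $C_\Lambda|Q|$.

Let $G_\sigma$ be the Gaussian density with covariance $\sigma I$, and let $\sigma_k=r_k^2$. Define
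\[
w_{k_*}=0,\qquad w_k=G_{\sigma_k}*\big(w_{k+1}+H\delta1_{E_k^+}\big).
\]
By \eqref{pack}, $0\leq w_k\leq C_\Lambda H\delta$. For small $\delta$, the function $w\mapsto w-Hw^2$ has derivative in $[\frac12,1]$ on this range. Put
\[
z_k=w_k-Hw_k^2,\quad u_k=G_{\sigma_k/2}*z_k,\quad \nu_k^2=G_{\sigma_k}*w_{k+1}^2-(G_{\sigma_k}*w_{k+1})^2.
\]
Then $z_k\geq G_{\sigma_k}*z_{k+1}+H\nu_k^2+\frac12H\delta\,G_{\sigma_k}*1_{E_k^+}$. The quantity $2\nu_k^2(x)$ is the mean of $|w_{k+1}(y)-w_{k+1}(y')|^2$ for a Gaussian pair $(y,y')$ centered at $(x,x)$. Convolving with $G_{\sigma_k/2}$ increases the covariance of this pair by a bounded factor, so $G_{\sigma_k/2}*\nu_k^2\geq c\nu_k^2$. Hence
\[
u_k\geq G_{3\sigma_k/2}*z_{k+1}+cH(\nu_k^2+\mu_k).
\]
This is \eqref{pot3}, with
\[
p_k=-\frac12\int_{\sigma_{k+1}/2}^{3\sigma_k/2}G_\sigma*z_{k+1}\,d\sigma.
\]
Finally, $\nabla^iG_\sigma$ has mean zero, and $|\nabla^iG_\sigma(y-\cdot)|^2/G_{\sigma_k}(x-\cdot)$ is integrable for $\sigma\leq3\sigma_k/2$, uniformly for $|y-x|\leq r_k$. So \eqref{pot2} follows from the Cauchy--Schwarz inequality.
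\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSlow}]
A \emph{state} is a pair $(A,g)$ with $A\neq0$ and $g$ positive definite. We identify states whose first entries are positive multiples of each other. Put $\Psi(A,g)=\Phi(Ag^{-1/2})$ and $N=D_A\Psi$, and write $N[M]=\tr(N^TM)$. Fix $\Phi_0>0$ so small that $\Psi(A,g)\leq4\Phi_0$ forces $A$ to be invertible with $d([A],[g^{1/2}])\leq\epsilon/2$. Let $\mathcal Z$ be the compact set of states with $g\in\cK$ and $\Phi_0\leq\Psi\leq4\Phi_0$. Let $\mathcal D\subset\mathcal Z$ be the subset where $N$ is singular.

By Lemma \ref{dichotomy}, each point of $\mathcal D$ has a neighborhood on which there are a constant unit vector $b$ and smooth vector functions $a,a'$, homogeneous of degree one in $A$, with
\[
a^TNb=0,\qquad q:=D_A^2\Psi[a\otimes b,a\otimes b]<0,\qquad a'^TNb=-q/4.
\]
Choose finitely many such triples, indexed by $i\in\mathbb Z/l$, with smooth cutoffs $0\leq\zeta_i\leq1$ compactly supported in these neighborhoods. Arrange that the interiors of the sets $\{\zeta_i=1\}$ cover the closure of an open set $\mathcal O\supset\mathcal D$. Let $\xi$ be a smooth cutoff that equals 1 near $\mathcal Z\setminus\mathcal O$ and is compactly supported where $\Psi$ is smooth and $N$ is invertible. Suppress the index $i$, and set
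\[
\gamma=\alpha\zeta\cos\theta\;a+\alpha^2\zeta^2\cos2\theta\;a'.
\]
Since $\frac12\cos^2\theta-\frac14\cos2\theta=\frac14$, Taylor's formula gives, for small $\alpha>0$ and all $\theta$,
\begin{equation}\label{gain}
\Psi(A+\gamma\otimes b,g)\leq\Psi(A,g)-c\alpha^2\zeta^2.
\end{equation}
We choose the remaining parameters in this order: $\alpha$ small, $\Lambda$ large, $H$ large, $\delta$ small.

\emph{The iteration.} Apply Lemma \ref{potential} and put $h_0=\id$. Given $h_k$, let $A_k=Dh_k$, $r=r_{k+1}$ and $\bar A=A_k*\rho_r$. Use the triple with index $i\equiv k\pmod l$, and evaluate $a,a',\zeta,\xi,N$ at the mollified state $(\bar A(x),g_k(x))$. Let
\[
\theta=\frac{b\cdot x}{r},\qquad\beta=\alpha\zeta N^Ta,\qquad Y=r^2\cos\theta\,(b\dv\beta-\partial_b\beta),
\]
and define $h_{k+1}=h_k+v$, where $v=v_1+v_2+v_3$ and
\[
v_1=r\alpha\zeta\sin\theta\;a,\qquad v_2=\tfrac r2\alpha^2\zeta^2\sin2\theta\;a',\qquad v_3=\xi N^{-T}(Y-\nabla p_k).
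\]
Because $\beta\cdot b=0$, we have $\dv Y=-r\sin\theta\dv\beta=-\dv(N^Tv_1)$. Thus
\begin{equation}\label{divid}
\dv\big(N^T(v_1+v_3)\big)=-\Delta p_k\quad\text{on the interior of }\{\xi=1\}.
\end{equation}

\emph{Estimates for one step.} Define
\[
m_k(x)=\frac{r_{k+1}}{|A_k(x)|}\sup_{B(x,3r_{k+1})}|D^2h_k|,\qquad e=m_k+C_\Lambda(\nu_k+\mu_k),
\]
and assume inductively that $m_k\leq\alpha$. Fix $x$, and normalize $|A_k(x)|=1$. On $B(x,r)$ we have $|\bar A-A_k(x)|\leq Cm_k$, and the derivatives of $(\bar A,g_k)$ of order $j=1,2,3$ are at most $Cer^{-j}$. Therefore, with all right sides evaluated at $x$,
\begin{gather}
Dv(x)=\gamma\otimes b+R,\qquad|R|\leq C\alpha e+C_\Lambda\nu_k,\label{Dv}\\
r|D^2v|\leq C(\alpha\zeta+e)\quad\text{on }B(x,r).\notag
\end{gather}
It follows that $|A_{k+1}-A_k|\leq C\alpha|A_k|$ and
\begin{equation}\label{memory}
m_{k+1}\leq\frac C\Lambda(\alpha\zeta+e).
\end{equation}
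This closes the induction, and shows that in fact $e\leq C\alpha/\Lambda$.

Suppose that the mollified state at $x$ lies in $\mathcal Z$. By \eqref{gain}, \eqref{pot1} and Taylor's formula, $\Psi_k=\Psi(A_k,g_k)$ satisfies
\[
\Psi_{k+1}-\Psi_k\leq-c\alpha^2\zeta^2+N[R]+Ce(\alpha\zeta+e)+C_\Lambda\mu_k.
\]
If this state is not in $\mathcal O$, we use \eqref{divid}. Since $|\nabla N|\leq Ce/r$ and $|v_1+v_3|\leq Cr(\alpha\zeta+e)$, and since $v_2$ contributes $O(\alpha^2\zeta e)$ to $R$, we obtain
\[
N[R]\leq-\Delta p_k+Ce(\alpha\zeta+e).
\]
If the state is in $\mathcal O$, then \eqref{Dv} and \eqref{pot2} give $N[R]\leq-\Delta p_k+C\alpha^2/\Lambda$.

Now let $\mathcal B_k=\Psi_k+u_k+C_0m_k^2$. Note that
\[
Ce(\alpha\zeta+e)\leq\tfrac c2\alpha^2\zeta^2+C'm_k^2+C_\Lambda(\nu_k^2+\mu_k).
\]
Take $C_0$ large, then $\Lambda$ large, then $H$ large. By \eqref{pot3} and \eqref{memory},
\begin{equation}\label{bellman}
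\mathcal B_{k+1}-\mathcal B_k\leq-\frac c4\alpha^2\zeta^2+\frac{C\alpha^2}{\Lambda}1_{\mathcal O}
\end{equation}
whenever the mollified state lies in $\mathcal Z$.

\emph{Conclusion.} Suppose that $\Psi_k(x)>3\Phi_0$ for some $k$, and let $k_2$ be the first such index. Let $k_1$ be the least index such that $\Psi_k(x)>2\Phi_0$ for $k_1\leq k\leq k_2$. The state moves by at most $C\alpha$ in each step. So $\Psi_{k_1}\leq2\Phi_0+C\alpha$, and \eqref{bellman} applies for $k_1\leq k<k_2$.

If $\alpha$ is small and the mollified state is in $\mathcal O$ at step $k$, then it stays in one set $\{\zeta_i=1\}$ for $l$ steps. Hence $\zeta=1$ at one of the steps $k,\dots,k+l-1$. For large $\Lambda$, the gain in \eqref{bellman} at that step exceeds $l$ losses. Thus all but the last $l$ losses are paid for, and $\mathcal B_{k_2}\leq\mathcal B_{k_1}+C\alpha^2$. This yields $\Psi_{k_2}\leq2\Phi_0+C\alpha<3\Phi_0$, a contradiction.

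So $\Psi_k\leq3\Phi_0$ for all $k$. Since the steps are small, $\det A_k>0$. The map $h=h_{k_*}$ is a local diffeomorphism at bounded distance from the identity, and hence a diffeomorphism. For small $\delta$ it satisfies $d([Dh],g)\leq\epsilon$.
\end{proof}

To localize Theorem \ref{ThmSlow}, we mollify at a variable scale.

\begin{lemma}\label{smooth}
Given $L$ and $\epsilon>0$, there are $\epsilon'>0$ and $C_1$ with the following property. Let $F$ be a locally bi-Lipschitz $L$-quasiconformal map of $\RR^n$. Let $t\geq0$ be a 1-Lipschitz function such that $U=\{t>0\}$ is bounded, and let $g:U\to\cX$. Suppose that for each $x\in U$, the mean of $d([DF(y)],g(x))$ over $y\in B(x,t(x))$ is at most $\epsilon'$. Then there is a locally bi-Lipschitz quasiconformal map $\tilde F$, equal to $F$ off $U$ and smooth in $U$, such that
\[
d([D\tilde F],g)\leq\epsilon\quad\text{and}\quad t|D^2\tilde F|\leq C_1|D\tilde F|\quad\text{in }U.
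\]
\end{lemma}

\begin{proof}
Let $t/2\leq\tilde t\leq t$, where $\tilde t$ is smooth in $U$ with $|\nabla\tilde t|+t|\nabla^2\tilde t|\leq C$. For small $\gamma>0$ put
\begin{equation}\label{varmoll}
\tilde F(x)=\int F(x+\gamma\tilde t(x)y)\rho(y)\,dy.
\end{equation}
Normalize $F$ on $B(x,t(x))$ by similarities. As $\epsilon'\to0$, every limit of such maps has a constant conformal structure on the ball. By Liouville's theorem it is there a M\"obius map composed with a linear map. These limits form a family that is compact in $C^2$ on the half ball.

Hence, given $\tau>0$, we may choose $\gamma$ and then $\epsilon'$ so that
\[
|F-\ell|\leq\tau\gamma t(x)|D\ell|\quad\text{on }B(x,4\gamma t(x))
\]
for an affine map $\ell$ with $[D\ell]=g(x)$. Formula \eqref{varmoll} reproduces affine maps. So $|D\tilde F(x)-D\ell|\leq C\tau|D\ell|$ and $\gamma t|D^2\tilde F(x)|\leq C|D\ell|$, which gives both estimates. The map $\tilde F$ is locally Lipschitz and quasiregular, and $|D\tilde F|$ is locally bounded below. It agrees with $F$ near infinity, so it has degree one and is a locally bi-Lipschitz homeomorphism.
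\end{proof}

Say that $g:\RR^n\to\cX$ is \emph{$\delta$-slow relative to} an open set $U$ if $g=I$ off $U$ and the following holds. On every closed ball $B$, the map $g$ is within $\delta$ of a constant outside a set of measure $\delta|B|$, and this constant is $I$ whenever $B\not\subset U$. If $F$ is $K$-quasiconformal, then $g\circ F^{-1}$ is $C\delta^c$-slow relative to $F(U)$, where $c$ and $C$ depend on $n$ and $K$. This follows from quasisymmetry and the $A_\infty$ property.

\begin{corollary}\label{local}
Given $L$ and $\epsilon>0$, there is $\delta>0$ with the following property. If $g$ is continuous, $d(g,I)\leq L$, and $g$ is $\delta$-slow relative to a bounded open set $U$, then there is a bi-Lipschitz map $h$ of $\RR^n$, equal to the identity off $U$, with $d([Dh],g)\leq\epsilon$ almost everywhere.
\end{corollary}

\begin{proof}
Theorem \ref{ThmSlow} gives a diffeomorphism $h_0$ with $d([Dh_0],g)$ as small as we wish. Apply Lemma \ref{smooth} to $h_0$, with $t=\dist(\cdot,\RR^n\setminus U)$ and the constant structure $I$. We obtain a map $h_1$, equal to $h_0$ off $U$, with $d([Dh_1],I)\leq\epsilon/2$ almost everywhere. Take $h=h_1^{-1}\circ h_0$.
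\end{proof}

\section{Factorization of Flows}

This section treats maps that can be built up smoothly from large scales to small ones. No topology is involved, and $n\geq3$ is arbitrary. We give $\RR^n\times(0,\infty)$ the hyperbolic metric.

\begin{definition}\label{flowdef}
Let $L\geq1$ and $M:(0,1)\to(0,\infty)$. A smooth map $\phi:\RR^n\times[0,\infty)\to\RR^n$, with $\phi_t=\phi(\cdot,t)$ and $A=D_x\phi$, is an \emph{$(L,M)$-flow} if the following hold.
\begin{enumerate}
\item[(F1)] Each $\phi_t$ is an $L$-quasiconformal diffeomorphism. We have $\phi_t(x)=x$ if $t\geq1$ or $|x|$ is large, and $\phi_t=\phi_0$ if $t$ is small.
\item[(F2)] $|\partial_t\phi|+t|\nabla_{x,t}A|\leq L|A|$.
\item[(F3)] If $t'\leq t$, then $t'|A(x,t')|+|\phi(x,t')-\phi(x,t)|\leq Lt|A(x,t)|$.
\item[(F4)] For each $\eta\in(0,1)$ there is a compact set $\cM\subset\RR^n\times(0,1]$ whose hyperbolic 1-neighborhood $\cM^+$ satisfies
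\[
\iint_{\cM^+\cap(B(x,r)\times(0,r))}\frac{dy\,dt}t\leq M(\eta)r^n\quad\text{for all }x\text{ and }r.
\]
If $t'\leq t$ and $\{x\}\times[t',t]$ misses $\cM$, then
\[
|A(x,t')-A(x,t)|+t^{-1}|\phi(x,t')-\phi(x,t)|\leq\eta|A(x,t)|.
\]
\end{enumerate}
We call $\phi_0$ the \emph{end map} of the flow.
\end{definition}

\begin{theorem}\label{ThmFlow}
The end map of an $(L,M)$-flow is a composition of $P$ maps that are $(1+\epsilon)$-quasiconformal, where $P$ depends only on $n$, $L$, $M$ and $\epsilon$.
\end{theorem}

\begin{proof}
Constants $c$ and $C$ depend only on $n$ and $L$. Fix $\epsilon_1\ll\epsilon$. We then choose $\epsilon_0\ll\epsilon_1$, then $\eta\ll\epsilon_0$, and finally $P$ large.

\emph{Generations.} Take $\cM$ from (F4). Let $\cN(x,t)$ be the hyperbolic volume of the part of $\cM^+$ in the cone $\{(y,r):r\geq t+\eta|x-y|\}$. This function is continuous, nonincreasing in $t$ and zero for $t\geq3$. Also $\cN(\cdot,0)$ has compact support. For every ball $B=B(x,r)$,
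\begin{equation}\label{blo}
\cN(\cdot,0)\geq\cN(x,r)\text{ on }B,\qquad\frac1{|B|}\int_B\big(\cN(y,0)-\cN(x,r)\big)\,dy\leq C_\eta,
\end{equation}
where $C_\eta$ depends on $n$, $\eta$ and $M(\eta)$. The first inequality is an inclusion of cones. For the second, heights below $2r$ are handled by Fubini's theorem and (F4). Above height $2r$, the difference of the two cones has hyperbolic volume at most $C\eta^{-n}$.

If $\{x\}\times[t',t]$ meets $\cM$ and has hyperbolic length greater than $\eta$, then $\cN(x,t')-\cN(x,t)>\sigma:=c\eta^{n+1}$. Define
\[
t_0=3,\qquad t_j(x)=\inf\{t>0:\cN(x,t)\leq j\sigma\}\quad(j\geq1).
\]
The functions $t_j$ are $\eta$-Lipschitz, decrease with $j$, and vanish identically for large $j$. For $j\geq1$ the set $U_j=\{t_j>0\}=\{\cN(\cdot,0)>j\sigma\}$ is bounded. Put
\[
\phi^j(x)=\phi(x,t_j(x)),\qquad A_j(x)=A(x,t_j(x)).
\]
By (F2),
\begin{equation}\label{gen1}
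|D\phi^j-A_j|\leq C\eta|A_j|\quad\text{a.e.},\qquad t_j|\nabla A_j|\leq C|A_j|.
\end{equation}
So $\phi^j$ is quasiregular and equals the identity near infinity. It is therefore a bi-Lipschitz $C$-quasiconformal map. The vertical segment between $t_{j+1}(x)$ and $t_j(x)$ either misses $\cM$ or has length at most $\eta$. By (F4) or (F2),
\begin{equation}\label{gen2}
|A_{j+1}-A_j|\leq C\eta|A_j|,\qquad|\phi^{j+1}-\phi^j|\leq C\eta\,t_j|A_j|.
\end{equation}

\emph{Model structures.} Fix $s\in\{0,\dots,P\}$. For the period $p\geq0$ write $i=pP$ and $j=i+s$, and set
\[
\psi=\psi_p^s=(\phi^i)^{-1}\circ\phi^j,\qquad J(x)=A_i(\psi(x))^{-1}A_j(x).
\]
The map $\psi$ is $C$-quasiconformal and is the identity off $U_i$. For $x\in U_i$, \eqref{gen1} shows that $\phi^i(B(x,ct_i))$ contains a ball of radius $c't_i|A_i|$ about $\phi^i(x)$. By (F3) and quasisymmetry, $|\psi(x)-x|\leq Ct_i(x)$. On $B(x,Ct_i(x))$ the functions $t_i$ and $|A_i|$ are comparable to their values at $x$. Together with \eqref{gen1}, \eqref{gen2} and (F3), this gives on $U_i$
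\begin{equation}\label{psi}
|D\psi-J|\leq C\eta|J|,\qquad t_j|D\psi|\leq Ct_i,\qquad|\psi_p^{s+1}-\psi_p^s|\leq C\eta\,t_i.
\end{equation}

For $g,g'\in\cX$ and $0\leq\chi\leq1$, let $g\#_\chi g'=g^{1/2}(g^{-1/2}g'g^{-1/2})^\chi g^{1/2}$. This interpolation is smooth and commutes with the action of invertible matrices. Let
\[
\chi=\chi_p=\min\Big\{1,\Big(\frac{\cN(\cdot,0)}{P\sigma}-p\Big)_+\Big\},
\]
so that $\chi=0$ off $U_i$ and $\chi=1$ on $U_{i+P}$. Put $\Theta_0=I$, and define
\begin{align*}
T(y)&=I\#_{s/P}[A_i(y)],&&y\in U_i,\\
\Theta_{p+1}(x)&=J(x)^*\,T(\psi(x)),&&x\in U_i,\\
\Gamma^s(x)&=J(x)^*\big(\Theta_p(\psi(x))\,\#_{\chi(x)}\,T(\psi(x))\big),&&x\in U_i\setminus U_{i+P}.
\end{align*}
As $p$ varies, the last formula defines $\Gamma^s$ on all of $\RR^n$. The definition of $\Theta_{p+1}$ does not involve $\Theta_p$, so all of these structures lie within distance $C$ of $I$. By \eqref{gen1} and \eqref{psi},
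\begin{equation}\label{theta}
t_{i+P}|\nabla\Theta_{p+1}|\leq t_j|\nabla\Theta_{p+1}|\leq C.
\end{equation}
By \eqref{gen2} and \eqref{psi}, replacing $s$ by $s+1$ moves $\Theta_{p+1}$ by at most $C(\eta+1/P)$. Using \eqref{theta} for the preceding period, we conclude that
\begin{equation}\label{chain}
d(\Gamma^s,\Gamma^{s+1})\leq C(\eta+1/P).
\end{equation}
If $s=0$, then $T=I$ and $J=I$, so $\Gamma^0=I$. If $s=P$, then $\Theta_p=T=[A_i]$. Hence $\Gamma^P=[A_{i+P}]$ on $U_i\setminus U_{i+P}$, that is, $\Gamma^P=[D\phi_0]$.

\emph{Realization.} For fixed $s$ we construct locally bi-Lipschitz quasiconformal maps $F_p$, starting from $F_0=\id$, such that
\begin{enumerate}
\item[(a)] $d([DF_p],\Gamma^s)\leq C\epsilon_1$ almost everywhere off $U_i$;
\item[(b)] $F_p$ is smooth in $U_i$, and there $d([DF_p],\Theta_p)\leq\epsilon_1$ and $t_i|D^2F_p|\leq C_2|DF_p|$.
\end{enumerate}
Here $C_2$ depends on $\epsilon_0$ and $\epsilon_1$, but not on $p$ or $P$. Note that (a) and (b) imply $K_{F_p}\leq C$.

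Given $F_p$, let $T'=(DF_p^{-1})^*T$ on $U_i$, where $DF_p^{-1}$ is the inverse matrix. Define a continuous structure $g$ on the target by
\[
g\big(F_p(\psi(x))\big)=I\#_{\chi(x)}T'(\psi(x))\quad(x\in U_i),\qquad g=I\text{ off }F_p(U_i).
\]
When $p=0$ we have $g=I$, and we let $h=\id$. When $p\geq1$, we claim that $g$ is as slow as we wish relative to $F_p(U_i)$, provided that $P$ is large. It suffices to check this for $g\circ F_p\circ\psi$ relative to $U_i$.

Consider a ball $B(x,r)$ and a small number $\gamma>0$. Suppose first that $r\leq\gamma t_i(x)$. Then the ball lies in $U_i$. Its image under $\psi$ has diameter at most $C\gamma^ct_i(x)$, by quasisymmetry, so $T'\circ\psi$ is nearly constant on it by (b). By \eqref{blo}, the mean oscillation of $\chi$ is at most $2C_\eta/(P\sigma)$. Suppose next that $r>\gamma t_i(x)$. Then $\cN(x,r/\gamma)\leq i\sigma$, and by \eqref{blo} the mean of $\chi$ on $B(x,r)$ is at most $C_\eta\gamma^{-n}/(P\sigma)$. Choosing $\gamma$ small and then $P$ large proves the claim.

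Corollary \ref{local} now gives a map $h$, equal to the identity off $F_p(U_i)$, with $d([Dh],g)\leq\epsilon_0$. Put $G=h\circ F_p\circ\psi$. Then $G=F_p$ off $U_i$. By \eqref{psi}, for almost every $x\in U_i$ the structure $[DG(x)]$ is within $\epsilon_0+C\eta$ of
\[
J(x)^*\big([DF_p(\psi(x))]\,\#_{\chi(x)}\,T(\psi(x))\big).
\]
On $U_i\setminus U_{i+P}$ this is within $C\epsilon_1$ of $\Gamma^s$, by (b). On $U_{i+P}$ it \emph{equals} $\Theta_{p+1}$. This is why errors do not accumulate from one period to the next.

By \eqref{theta}, $\Theta_{p+1}$ oscillates by at most $\epsilon_0$ on each ball $B(x,c\epsilon_0t_{i+P}(x))$. If $\epsilon_0$ is small in terms of $\epsilon_1$, Lemma \ref{smooth} applies to $G$ with $t=c\epsilon_0t_{i+P}$ and the structure $\Theta_{p+1}$. It produces a map $F_{p+1}$, equal to $G$ off $U_{i+P}$, that satisfies (a) and (b).

For large $p$ the set $U_i$ is empty. So we obtain a quasiconformal map $F^s$ with $d([DF^s],\Gamma^s)\leq C\epsilon_1$ almost everywhere. We may take $F^0=\id$ and $F^P=\phi_0$. By \eqref{chain} and \eqref{dK}, each map $F^{s+1}\circ(F^s)^{-1}$ is $(1+\epsilon)$-quasiconformal, and the composition of these maps is $\phi_0$.
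\end{proof}

\section{Uniform Bounds on Smoothing}

To apply Theorem \ref{ThmFlow} to a general quasiconformal map, we must smooth the map at every scale with uniform bounds. We must also keep the smoothing nearly stationary outside a Carleson set. The following theorem does both.

\begin{theorem}\label{ThmSmooth}
Let $f$ be a $K$-quasiconformal map of $\RR^n$ that is the identity outside a bounded set. Assume that $n\neq4$, or that $K\leq K_1$ for a certain $K_1(n)>1$. After conjugation by a dilation, $f$ is a uniform limit of end maps of $(L,M)$-flows, where $L$ and $M$ depend only on $n$ and $K$.
\end{theorem}

We first show how this finishes the proofs of the main results.

\begin{proof}[Proof of Theorems \ref{ThmMain} and \ref{ThmLocal}]
For fixed $P$ and $\epsilon$, the class of compositions of $P$ maps that are $(1+\epsilon)$-quasiconformal is closed under locally uniform convergence to a homeomorphism. To see this, normalize the partial products by similarities and use compactness. So Theorems \ref{ThmFlow} and \ref{ThmSmooth} give the conclusion for maps that agree with a similarity outside a bounded set.

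Let $f$ be $K$-quasiconformal. After a reflection we may assume that $f$ is sense-preserving. By Sullivan's annulus theorem \cite{Su}, in the quantitative form of \cite[\S5]{TV1}, for every $R$ there is a $K'(n,K)$-quasiconformal map that equals $f$ on $B(0,R)$ and equals a similarity outside a bounded set. Letting $R\to\infty$ proves Theorem \ref{ThmMain}.

For Theorem \ref{ThmLocal} we need $K'\leq K_1$. As $K\to1$, normalized $K$-quasiconformal maps of $\RR^n$ tend to similarities. Thus the mollifications of $f$ are diffeomorphisms with dilatation close to 1, and we may assume that $f$ is smooth. Apply \eqref{varmoll}, with $t$ the distance to the complement of $\{R<|x|<4R\}$. The result equals $f$ on $B(0,R)$, has dilatation close to 1, and is $C^1$-close to a similarity on $\{2R\leq|x|\leq3R\}$, after rescaling. A cutoff joins it to that similarity.
\end{proof}

The proof of Theorem \ref{ThmSmooth} uses three facts from topology. Below $B$ is an open cube.

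\begin{enumerate}
\item[(T1)] (Edwards and Kirby \cite[Theorem 5.1]{EK}.) Let $E\subset B$ be compact, let $D$ be closed, and let $V$ be a neighborhood of $D$. There is a continuous map $e\mapsto\hat e$, defined for embeddings $e:B\to\RR^n$ close to the inclusion, such that $\hat e$ is a homeomorphism of $\RR^n$ supported in a fixed compact subset of $B$. It satisfies $\hat e=e$ on $E$ and $\widehat{\id}=\id$. If $e=\id$ on $V\cap B$, then $\hat e=\id$ on $D$.

\item[(T2)] Let $n\neq4$, and let $X\subset\RR^n$ be a closed polyhedron with bounded complement. The homeomorphisms of $\RR^n$ that are local diffeomorphisms near $X$ fall into finitely many classes. If $e$ and $e'$ are in the same class, then $e'\circ e^{-1}$ is a uniform limit of diffeomorphisms that agree with it on $e(X)$. Suppose that $X$ is $\RR^n\setminus B$, or the union of this set with a smaller concentric closed cube. Then every such homeomorphism with compact support in $B$ is in the class of the identity.

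\item[(T3)] If $n\neq4$, the group of compactly supported diffeomorphisms of $B$ has finitely many components \cite{Ce1,Ce2,KM}. By rescaling, each component has a representative supported in any given ball in $B$.
\end{enumerate}

Here is how (T2) follows from \cite{KS} when $n\geq5$. The class of $e$ is the concordance class, relative to $X$, of the smooth structure pulled back by $e$. These classes correspond to the elements of $[\RR^n/X,\mathrm{Top}/\mathrm O]$ by \cite[Essay IV, Theorem 10.1]{KS}. This set is finite, since $\mathrm{Top}/\mathrm O$ has finite homotopy groups. Concordant structures are related by arbitrarily small isotopies relative to $X$ \cite[Essay I, Theorem 4.1]{KS}, and this gives the approximation. When $X=\RR^n\setminus B$, the last assertion follows from the Alexander trick. Adding a concentric cube to $X$ does not change it: the kernel of the map that forgets this cube is the image of $\pi_1(\mathrm{Top}/\mathrm O)=0$. When $n=3$ there is only one class, by the theorems of Moise \cite{Mo} and Munkres \cite{Mu}.

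Call a diffeomorphism \emph{elementary in $B$} if it is smoothly isotopic to the identity with compact support in $B$. Call a smooth map $h$ \emph{$L$-regular} on a set if $|h|+|Dh|+|D^2h|+|(Dh)^{-1}|\leq L$ there. The point of the next lemma is that $L'$ does not depend on the derivatives of $h$ outside $V$.

\begin{lemma}\label{normalize}
Let $n\neq4$. Let $E\subset B$ be a compact polyhedron, let $D$ be a closed polyhedron, and let $V$ be an open neighborhood of $D$. Let $\cF$ be a compact family of homeomorphisms of $\RR^n$. For every $\epsilon>0$ there is $\delta>0$, and for every $L$ there is $L'$, with the following property. Suppose that $h:B\to\RR^n$ is a smooth embedding that is $L$-regular on $V\cap B$, and that $|F^{-1}\circ h-\id|\leq\delta$ for some $F\in\cF$. Then there is a diffeomorphism $\theta$, elementary in $B$, such that $\theta=\id$ on $D$, $|\theta-\id|\leq\epsilon$, and $h\circ\theta$ is $L'$-regular on $E$.
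\end{lemma}

\begin{proof}
Let $\delta$ be small in terms of $\epsilon$ and (T1). It suffices to show that every sequence $(h_i,F_i)$ satisfying the hypotheses has a subsequence on which one $L'$ works. We may assume that $F_i$ converges, that $h_i$ converges in $C^1_{\mathrm{loc}}(V\cap B)$, and that all terms are very close to the first. On a slightly smaller cube, $e_i=h_i^{-1}\circ h_1$ is then within $3\delta$ of the identity. On a prescribed compact subset of $V\cap B$, it is $C^1$-close to the identity and uniformly bounded in $C^2$.

Let $\zeta$ be a smooth function that vanishes near $D\cap\overline B$ and equals 1 outside a compact subset of $V$. Put $e_i'=\id+\zeta(e_i-\id)$. This is a local diffeomorphism of degree one, so it is an embedding on a slightly smaller cube. Fix a compact polyhedral neighborhood $E'\subset B$ of $E$. The maps $h_i\circ e_i'$ are uniformly regular on $E'$: they equal $h_1$ where $\zeta=1$, and elsewhere both factors are uniformly regular.

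By (T1) there are homeomorphisms $\hat e_i$, uniformly close to the identity, that equal $e_i'$ near $E'$. They equal the identity near $D$ and near the complement of a fixed cube $B'\Subset B$. Apply (T2) with $X=E'\cup D\cup(\RR^n\setminus B')$. After passing to a subsequence, all $\hat e_i$ with $i\geq2$ are in the same class. So there are diffeomorphisms $\theta_i$, close to the identity, that equal $\hat e_i\circ\hat e_2^{-1}$ on $\hat e_2(X)$. On the neighborhood $\hat e_2(E')$ of $E$ we have
\[
h_i\circ\theta_i=(h_i\circ e_i')\circ(e_2')^{-1},
\]
and these maps are uniformly regular. Finally, by (T3), we pass to a subsequence on which the isotopy class of $\theta_i$ is constant. Composing with one fixed diffeomorphism supported in a tiny ball of $B\setminus D$ makes all $\theta_i$ elementary. (If $B\subset D$, they are the identity already.)
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSmooth}]
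Let $R$ be a large constant and let $\Lambda$ be a much larger power of 2, both depending only on $n$. Cubes of level $k$ are the closed cubes of the grid of side $r_k=\Lambda^{-k}$. Put $f_k=f*\rho_{r_k}$. For a cube $Q$ of level $k$ with center $x_Q$, let $s_Q=\diam f(Q)$.

To \emph{normalize} a map at $Q$ is to use the coordinates $(x-x_Q)/r_k$ in the domain of $f$ and $(y-f(x_Q))/s_Q$ in its target. The normalizations of $f$ lie in a compact family $\cF$ that depends only on $n$ and $K$. Color the cubes of each level with boundedly many colors, so that the cubes $5Q$ of any one color are disjoint.

Call $Q$ \emph{$\tau$-good} if $|f-\ell|\leq\tau s_Q$ on $5Q$ for some affine map $\ell$. If $\tau$ is small, then $\ell$ has bounded dilatation. Moreover, after normalization, $f_k$ and $f_{k+1}$ are $C^2$-close to $\ell$ on $2Q$. We will fix one small $\tau$, and speak of \emph{good} and \emph{bad} cubes. Say that $h$ is \emph{$\delta$-close at level $k$} if $|f^{-1}\circ h-\id|\leq\delta r_k$.

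We construct diffeomorphisms $h_k$ and unions $Y_k$ of cubes of level $k$ such that
\begin{enumerate}
\item[(I1)] $h_k$ is $\delta$-close at level $k$;
\item[(I2)] the normalizations of $h_k$ at cubes of level $k$ satisfy local bounds, independent of $k$, on all derivatives and on $(Dh_k)^{-1}$;
\item[(I3)] $h_k=f_k$ on $Y_k$.
\end{enumerate}
After a dilation, $f$ is supported in a tiny ball, and we may start with $h_1=f_1$ and $Y_1=\RR^n$.

Given $h_k$ and $Y_k$, call a cube of level $k$ \emph{quiet} if all cubes of level $k$ within distance $Rr_k$ of it are good and contained in $Y_k$. Let $Z$ be the union of the quiet cubes. Call a cube \emph{opened} if it is good but not quiet. Define
\[
Y_{k+1}=Z\cup\bigcup_{Q\text{ opened}}\tfrac14Q.
\]
We pass from $h=h_k$ to $h_{k+1}$ in five steps, each given by an isotopy.

\emph{Step 1: the quiet region.} Let $\zeta$ be a cutoff that equals 1 within distance $Rr_k/2$ of $Z$ and is supported within distance $3Rr_k/4$ of $Z$. Replace $h$ by $h+\zeta(f_{k+1}-f_k)$, using the straight-line isotopy. For small $\tau$, the new map is $2\delta$-close at level $k$.

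If $K\leq K_1$, then all cubes are good, by compactness. In that case $Z=\RR^n$ at every level, we take $h_k=f_k$, and the remaining steps are omitted. This covers $n=4$.

\emph{Step 2: approximation.} Put $e=h^{-1}\circ f$. Go through the colors, and treat each cube $Q$ of level $k$ for which $5Q$ misses the $r_k$-neighborhood of $Z$. By (T1) there is a homeomorphism $\hat e_Q$, supported in $5Q$, that equals $e$ near $Q$ and equals the identity near the cubes treated earlier. Replace $e$ by $\hat e_Q^{-1}\circ e$. The neighborhoods are taken to shrink by a fixed amount with each color, so only finitely many configurations occur. All of this is possible if $\delta$ is small, and we now fix $\delta$.

At the end, $f=h\circ\Xi\circ e'$, where $\Xi$ is a composition of boundedly many layers of maps $\hat e_Q$ with disjoint supports. The map $e'$ is the identity on every treated cube. Within distance $Rr_k/4$ of an untreated cube, the original $e$ is $f_{k+1}^{-1}\circ f$. By the continuity in (T1), $e'$ is as close to the identity as we wish on the untreated cubes, provided that $\tau$ is small.

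The normalized maps $\hat e_Q$ form a precompact family. By (T2) and (T3), they can be approximated to any prescribed accuracy by elementary diffeomorphisms from a finite list. Compose $h$ with these approximations in place of $\Xi$. For any prescribed $\delta_0>0$, we can thus arrange that $h$ is $\delta_0$-close at level $k+1$. It still equals $f_{k+1}$ near $Z$. Its normalizations lie in a family that is precompact in $C^\infty$.

\emph{Step 3: the opened cubes.} If $Q$ is opened, then $e=h^{-1}\circ f_{k+1}$ is a smooth embedding of $Q$ that is very close to the identity. By (T1), the last assertion of (T2), and (T3), there is a diffeomorphism $\theta$, elementary in the interior of $\frac34Q$ and close to the identity, with $\theta=e$ on $\frac12Q$. By precompactness, we can choose $\theta$ from a finite list if we ask only that $h\circ\theta$ be $C^2$-close to $f_{k+1}$ on $\frac12Q$. Replace $h$ by $h\circ\theta$ in each opened cube.

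Now $h$ is $C^2$-close to $f_{k+1}$ on the $2r_{k+1}$-neighborhood of $Y_{k+1}$. Its normalizations at level $k+1$ are therefore $L_0$-regular there, with $L_0=L_0(n,K)$.

\emph{Step 4: uniform bounds.} Go through the colors at level $k+1$. For each cube $Q\not\subset Y_{k+1}$, apply Lemma \ref{normalize} in $5Q$. Take $E$ to be a neighborhood of $Q$. Take $D\subset V$ to be neighborhoods of the union of $Y_{k+1}$ and the cubes treated earlier. These polyhedral neighborhoods shrink by a fixed amount with each color, but keep width at least $r_{k+1}/2$.

If $\delta_0$ and $\tau$ are small, the resulting map is $\delta/2$-close at level $k+1$. It is unchanged near $Y_{k+1}$. All its normalizations at level $k+1$ are $L_1$-regular, where $L_1$ depends only on $n$ and $K$. In particular, \emph{$L_1$ does not depend on the bounds in \textup{(I2)}}. The inputs to the lemma lie in a family that is precompact in $C^\infty$, and regularity is stable under small $C^2$ perturbations if we double the constant. So at each color the maps $\theta$ can again be taken from a finite list.

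\emph{Step 5: mollification.} Put
\[
h_{k+1}=\zeta f_{k+1}+(1-\zeta)\,h*\rho_{\gamma r_{k+1}}.
\]
Here $\zeta=1$ on $Y_{k+1}$, $\zeta$ is supported within $r_{k+1}/4$ of $Y_{k+1}$, and $\gamma$ is small in terms of $L_1$ and $\delta$. This is a $C^1$-small change, which we make by the straight-line isotopy. Now (I1)--(I3) hold at level $k+1$, with bounds in (I2) that depend only on $n$ and $K$.

There is no circularity in these choices. We choose $\delta$, then $\delta_0$, then $\tau$. These determine $L_1$ and the bounds in (I2). The finite lists are chosen last.

\emph{The flow.} Fix one isotopy for each member of the finite lists. For $t\in[r_{k+1},r_k]$, let $\phi_t$ run through the five steps, from $h_k$ to $h_{k+1}$, pausing at the ends of each isotopy. On $[r_1,1]$, use the straight-line isotopy from the identity to $f_1$. Stop at some level $k_*$, and set $\phi_t=h_{k_*}$ for $t\leq r_{k_*}$. By (I1), the end maps converge uniformly to $f$ as $k_*\to\infty$.

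Far from the origin all cubes are quiet, and $\phi_t$ is the identity there. Only finite lists are used, so for $t\geq r_{k_*}$ the normalizations of $\phi$ at $(x,t)$ have uniformly bounded derivatives and uniformly invertible $A$. In particular
\[
t|A(x,t)|\approx\diam f(B(x,t)),\qquad|\phi(x,t)-f(x)|\leq C\diam f(B(x,t)).
\]
This gives (F1)--(F3).

\emph{The Carleson condition.} Call a family of cubes \emph{Carleson} if its members inside any cube $Q_0$ of the grids have total measure at most $C|Q_0|$. This property is preserved when we add all cubes of the same level within a bounded relative distance. We need three such families, with constants that depend only on $n$, $K$ and the parameters shown.

First, for each $\eta'>0$, the cubes that are not $\eta'$-good form a Carleson family. Indeed, Azzam \cite{A} proved that for a quasiconformal map of $\RR^n$, $\omega_f(x,r)^2\,dx\,dr/r$ is a Carleson measure. Here
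\[
\omega_f(x,r)^2=\inf_\ell\frac1{|B(x,r)|}\int_{B(x,r)}\Big(\frac{|f-\ell|}{r|D\ell|}\Big)^2,
\]
with the infimum over nonconstant affine maps. By equicontinuity, smallness of $\omega_f$ on a ball containing $10Q$, of comparable size, implies that $Q$ is $\eta'$-good.

Second, the opened cubes form a Carleson family. Suppose that $x\in\frac18Q$, with $Q$ opened at level $k$. Then $Y_{k+1}\supset B(x,r_k/16)$. If no bad cube of level $k+1$ lies within $2Rr_{k+1}$ of $x$, then the cubes of level $k+1$ at and adjacent to $x$ are quiet, because $\Lambda\gg R$. Hence $Y_{k+2}\supset B(x,r_{k+1}/16)$, and we can repeat the argument. So $x$ lies in no further opened cube until we reach a level $j$ with a bad cube within $2Rr_j$ of $x$. For $x\in Q_0$, the number of opened cubes $Q\subset Q_0$ with $x\in\frac18Q$ is therefore at most one plus the number of such levels $j$ below that of $Q_0$. Integrating over $Q_0$ proves the claim. It follows that the cubes that are not quiet form a Carleson family.

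Third, let $A_Q$ be the mean of $Df$ on $Q$, and let $r_Q$ be the side of $Q$. Declare the cubes of level 1 to be \emph{stopping cubes}. Inductively, declare $Q$ to be stopping if $|A_Q-A_{Q^*}|>\eta's_Q/r_Q$, where $Q^*$ is the smallest stopping cube that strictly contains $Q$. To see that the stopping cubes form a Carleson family, fix $Q_0$ and normalize $s_{Q_0}=r_{Q_0}$. Then $\int_{Q_0}|Df|^2\leq C|Q_0|$. By the $A_\infty$ property, there is $c>0$ such that the maximal cubes $Q\subset Q_0$ with $s_Q\leq cr_Q$ cover at most half of $Q_0$. Consider the stopping cubes in $Q_0$ that lie in none of these. The maximal ones have total measure at most $|Q_0|$. By the orthogonality of martingale differences, the others satisfy
\[
\sum|Q|\leq(c\eta')^{-2}\sum|A_Q-A_{Q^*}|^2|Q|\leq C(\eta')|Q_0|.
\]
Iterating inside the maximal cubes with $s_Q\leq cr_Q$ gives the claim.

Given $\eta$, let $\eta'$ be a small multiple of $\eta$. Mark a cube $Q$ of level $k<k_*$ if it is not $\eta'$-good, or is a stopping cube, or meets a cube of level $k$ that is not quiet. Let $\cM$ be the union of $\RR^n\times[r_1,1]$ and the boxes $Q\times[r_{k+1},r_k]$ over marked cubes. Discard the part of $\cM$ far from the origin, where $\phi_t$ is the identity. The three packing estimates give the integral bound in (F4).

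Over an unmarked cube $Q$ of level $k$, only Step 1 acts, so $\phi_t$ is a convex combination of $f_k$ and $f_{k+1}$. On the box over $Q$ we thus have
\[
|A-A_Q|\leq C\eta'|A_Q|,\qquad|f_k-f_{k+1}|\leq C\eta's_Q,\qquad|A_Q|\approx s_Q/r_Q.
\]
The cubes met by a vertical segment that misses $\cM$ all have the same $Q^*$. Hence $A$ varies by at most $C\eta'|A|$ along the segment. The displacements over successive boxes add up to at most $C\eta't|A|$, where $t$ and $A$ are taken at the top of the segment, because $s_Q$ decays geometrically along nested cubes. Below $r_{k_*}$ the flow is stationary. This proves (F4), and the theorem follows.
\end{proof}

\end{document}
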